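\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\z}{\mathfrak z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ii}{\mathfrak i}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\bbG}{\mathbb G}
\newcommand{\one}{\mathbf 1}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}
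\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{displaytheorem}{Theorem}
\renewcommand{\thedisplaytheorem}{\Alph{displaytheorem}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Irreducible representations and $2$-regular elements]{Characterization of irreducible representations of $p$-adic groups and $2$-regular elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Call a regular semisimple element $\gamma$ of a reductive $p$-adic group $n$-regular if $\val(\alpha(\gamma)-1)\le n$ for every root $\alpha$. For $n=0$ these are the very regular elements. We prove that, when $p$ is large, every irreducible smooth representation is determined by its character on $2$-regular elements. The bound $2$ depends neither on the group nor on the depth, and nothing is assumed about the tori involved. In depth zero, the irreducible characters are linearly independent already on $1$-regular elements. As an application, the Jacquet--Langlands character relation for any inner form need only be checked on $2$-regular elements. The main tool is an uncertainty principle for invariant distributions on the Lie algebra.
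\end{abstract}

\maketitle

\section{Introduction}

How close to the singular set must one go in order to recognize a representation of a $p$-adic group from its character? For discrete series of real groups, Harish-Chandra showed that the regular elements of a compact Cartan subgroup are enough. Henniart \cite{Hen92,Hen93} found that certain supercuspidal representations of $\mathrm{GL}_n$ are recognized on the \emph{very regular} elements, which are as far from the singular set as possible. Adler--Spice \cite{AS09} and Kaletha \cite{Kal19} raised the problem for general groups. Chan and Oi \cite{CO23} solved it for regular supercuspidal representations attached to a torus with sufficiently many very regular elements.

Chan and Oi also identified two obstructions. Some tori, such as the ramified elliptic tori of $\mathrm{SL}_n$, have no very regular elements. And distinct supercuspidal representations which are not regular can have the same character on the very regular set \cite[Sections 1.2 and 8.3]{CO23}. We show that both obstructions disappear once very regularity is relaxed by a fixed amount, the same for all groups.

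Let $F$ be a finite extension of $\mathbb Q_p$ with ramification index $e$. Normalize the valuation of $\overline F$ by $\val(F^\times)=\mathbb Z$, and let $G$ be a connected reductive group over $F$. We say that a regular semisimple element $\gamma\in G(F)$ is \emph{$n$-regular} if
\[
\val(\alpha(\gamma)-1)\le n\qquad\text{for every root $\alpha$ of the maximal torus containing $\gamma$.}
\]
Thus $0$-regular means very regular. Fix an integer $N\ge2$. \emph{Throughout the paper we assume that $p>Ce$, for a constant $C$ depending only on $\dim G$ and $N$.} For a group over a number field, this holds at almost all places.

\begin{displaytheorem}\label{thm:A}
Two irreducible smooth representations of $G(F)$ whose characters agree on the $2$-regular elements are isomorphic. More generally, the characters of any $N$ pairwise non-isomorphic irreducible smooth representations are linearly independent on the $2$-regular elements.
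\end{displaytheorem}

The theorem covers singular and unipotent supercuspidal representations, and also those which are not supercuspidal or not tempered. It also shows that an $L$-packet of bounded size is determined by its stable character on the $2$-regular set.

For a concrete case, take the supercuspidal representation attached to a generic character of depth greater than $2$ of an elliptic maximal torus $S$. On $2$-regular elements, its character formula \cite{AS09,DS18,Kal19} reduces to a sum over a Weyl group, as in Harish-Chandra's formula. By Theorem \ref{thm:A}, that sum characterizes the representation among all irreducible representations, whatever the torus $S$.

In depth zero we obtain more.

\begin{displaytheorem}\label{thm:B}
The characters of all irreducible representations of $G(F)$ of depth zero are linearly independent on the $1$-regular elements.
\end{displaytheorem}

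Here $1$ cannot be replaced by $0$. The two cuspidal representations of $\mathrm{SL}_2(\mathbb F_q)$ of dimension $(q-1)/2$ give supercuspidal representations which very regular elements do not separate.

One use of characterization theorems is to identify correspondences. Our method gives the following criterion for the local Jacquet--Langlands correspondence.

\begin{displaytheorem}\label{thm:C}
Let $G^*$ be the quasi-split inner form of $G$. Let $\Theta$ and $\Theta^*$ be linear combinations of at most $N$ irreducible characters of $G(F)$ and $G^*(F)$, with $\Theta^*$ stable. If $\Theta(\gamma)=\Theta^*(\gamma^*)$ for all related strongly regular elements which are $2$-regular, then the same holds for all related strongly regular elements.
\end{displaytheorem}

\subsection{Outline: results and methods}

Behind Harish-Chandra's theory lies the fact that an invariant eigendistribution on a real semisimple Lie algebra cannot vanish on the regular set unless it is zero \cite{HC65}. We prove a $p$-adic counterpart. Call a semisimple $Y\in\g$ \emph{$n$-regular} if $\val(\alpha(Y))\le n$ for every root $\alpha$. The role of the infinitesimal character is played by the \emph{polar class} of an element of $\g$. This is its semisimple part, taken modulo integral elements of a Cartan subalgebra and up to the Weyl group.

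\begin{displaytheorem}\label{thm:D}
Let $\theta$ be an invariant distribution on $\g$ supported on topologically nilpotent elements. Assume that the support of its Fourier transform meets at most $N$ polar classes. If $\theta$ vanishes on the open set of $2$-regular elements, then $\theta=0$.
\end{displaytheorem}

In Part \ref{part:zero} we treat the polar class $0$, for which $1$-regular elements suffice (Theorem \ref{thm:zero}). Equivalently, the Fourier transforms of nilpotent orbital integrals are linearly independent on the topologically nilpotent $1$-regular elements. The geometric input is that a generic element in the intersection of the radicals of two Iwahori subalgebras is $1$-regular. For split groups in equal characteristic this follows from a theorem of Finkelberg--Kazhdan--Varshavsky \cite[Theorem 3.8]{FKV}, proved with the dimension formula for affine Springer fibers. We give a direct proof, using two commuting connections, which works in our setting and gives uniform estimates.

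In Part \ref{part:descent} we descend a distribution to centralizers in two ways, directly and through its Fourier transform, and we show that the two operations commute. The underlying computations are of a familiar kind; compare \cite{HC99,KM06,AK07,AS09,Spi18}.

In Part \ref{part:char} we prove Theorem \ref{thm:D}. The roots on which a polar class has a pole of order greater than $1$ are dealt with at depths in $(0,1]$, by moving along a central direction. What is left is a rescaled depth zero problem, which Part \ref{part:zero} solves at depths in $(1,2]$. This explains the constant $2$. We then show that the pieces of an irreducible character satisfy the hypothesis of Theorem \ref{thm:D}. At the identity, this is close to the $\Gamma$-asymptotic expansions of Kim--Murnaghan \cite{KM06}.

\subsection{Limitations}

Our hypothesis on $F$ is stronger than that of \cite{CO23}, where $p$ need only be prime to the order of the Weyl group and $F$ may have positive characteristic. We use the exponential map, as well as estimates which need $p$ to be large.

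We do not know whether $2$ can be replaced by $1$ in Theorem \ref{thm:A}. Finally, character values on $2$-regular elements are not always as simple as on very regular ones. Simple supercuspidal representations of $\mathrm{SL}_2$, for example, produce Kloosterman sums there.

\section{Notations and assumptions}\label{sec:notation}

Let $\cO$, $\fp$, $\varpi$ and $k=\mathbb F_q$ be the ring of integers of $F$, its maximal ideal, a uniformizer and the residue field. Fix a character $\psi$ of $F$ which is trivial on $\fp$ but not on $\cO$. We use the same letter for a group and its $F$-points, and the gothic letter for the $F$-points of its Lie algebra. We write $W$ for the absolute Weyl group of $G$ and $\cB(G)$ for its building. Moy--Prasad lattices are written $\g_{x,r}$, and $\g_r=\bigcup_x\g_{x,r}$. The symbol $-r+$ means $(-r)+$. For semisimple $Y$, the centralizers are $G_Y$ and $\g_Y$.

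\emph{Bounded} means bounded in terms of $\dim G$ and $N$, and $C$ denotes bounded constants. We write $\doteq$ for equality up to a nonzero factor.

Our assumption on $p$ gives the following standard facts \cite{AR00,AD02}. They hold for $G$ and for every connected reductive subgroup $H\subset G$ of maximal rank.

\begin{enumerate}[label=(P\arabic*)]
\item Every maximal torus splits over a tame extension whose ramification index divides a bounded integer $m$. Put $\epsilon=1/(2m)$. All depths lie in $2\epsilon\mathbb Z$. We call an odd multiple $t$ of $\epsilon$ a \emph{level}; then $\h_t=\h_{t+}$.
\item There is an invariant symmetric form $\langle\,,\rangle$ on $\g$ for which the dual of $\h_{x,r}$ in $\h$, relative to $\fp$, is $\h_{x,-r+}$. This remains true over tame extensions. For $x\in\cB(H)$, the splitting $\g=\h\oplus\h^\perp$ respects the filtrations at $x$.
\item The set $\h_r$ is open and closed. It consists of the elements whose semisimple part lies in $\ft_r$ for some Cartan subalgebra $\ft$, so $\h_r=\h\cap\g_r$. A coset of $\h_{x,r+}$ in $\h_{x,r}$ lies in $\h_{r+}$ if it contains a nilpotent element, and is disjoint from $\h_{r+}$ otherwise.
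\item Every nonzero coset in $\ft_r/\ft_{r+}$ contains a \emph{good} element $Y$ of depth $r$. This means that each root $\alpha$ of $G$ satisfies $\alpha(Y)=0$ or $\val(\alpha(Y))=r$.
\item The exponential is an equivariant bijection $\g_{0+}\to G_{0+}$. It carries $\g_{x,0+}$ onto $G_{x,0+}$ and Haar measure to Haar measure.
\end{enumerate}

Let $t$ be a level. A \emph{$t$-head} in $\h$ is a sum $Y=\sum_jY_j$, possibly empty, of good elements of one Cartan subalgebra, with distinct depths less than $t$. A root vanishes on $Y$ if and only if it vanishes on every $Y_j$; otherwise $\val(\alpha(Y))<t$. By (P3) and (P4), every element of $\h$ lies in $Y+(\h_Y)_t$ for some $t$-head $Y$.

Put $\psi_\xi(\eta)=\psi(\langle\xi,\eta\rangle)$ and $\hat f(\xi)=\int f\psi_\xi$. For a distribution $\theta$, define $\check\theta$ by $\theta(f)=\check\theta(\hat f)$. We call the support of $\check\theta$ the \emph{spectrum} of $\theta$. The \emph{polar class} of $\xi\in\g$ is the image of its semisimple part in $(\ft(\overline F)/\ft(\overline F)_0)/W$. It is a locally constant function of $\xi$.

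\begin{lem}\label{lem:shift}
Let $M\subset G$ be a twisted Levi subgroup, $\z$ the center of $\m$, and $Y$ an element of a Cartan subalgebra of $\m$. The set of $Z\in\z_{0+}$ such that $\val(\alpha(Y+Z))>1$ for some root $\alpha$ outside $M$ has relative measure at most $(\dim G)/q$.
\end{lem}

\begin{proof}
As $p$ is large, $\alpha$ takes a unit value on $\z(\overline F)_0$. By tameness, this module is spanned by rescalings of elements of $\z$ of depth in $(0,1]$. Hence $\{Z:\val(\alpha(Z))>1\}$ is a proper $\cO$-submodule of $\z_{0+}$. The set excluded by $\alpha$ is empty or a coset of this submodule.
\end{proof}

\part{Distributions of depth zero}\label{part:zero}

\section{Regular elements in pairs of parahoric subalgebras}

Let $\Omega$ be the set of $1$-regular elements. In this section we show that the complement of $\Omega$ is negligible in the intersection of two parahoric subalgebras, even after weighting by Springer fibers.

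\subsection{Two Iwahori subalgebras}

We work over the maximal unramified extension $F^\ur$, with ring of integers $\cO^\ur$. Let $\ii,\ii'$ be Iwahori subalgebras with pro-nilpotent radicals $\ii_+,\ii'_+$, and put $\fl=\ii_+\cap\ii'_+$. Let $D$ be the invariant polynomial equal to $\prod_\alpha\alpha$ on Cartan subalgebras. Let $D_\fl$ be a scalar multiple of $D$ whose coefficients in a basis of $\fl$ are integral and not all divisible by $\varpi$.

\begin{lem}\label{lem:iwahori}
If $Y\in\fl$ and $D_\fl(Y)$ is a unit, then $Y$ is $1$-regular.
\end{lem}

\begin{proof}
Let $R=\cO^\ur[\fl][D_\fl^{-1}]$, and regard $Y$ for the moment as the tautological element of $\fl\otimes R$. Define $Z$ by
\[
\langle Z,\cdot\,\rangle=\varpi\,dD_Y/D(Y).
\]
This form maps $\fl$ into $\varpi R$, and the dual lattice of $\fl$ is $\ii+\ii'$. So we can write $Z=Z_1-Z_2$ with $Z_1\in\ii\otimes R$ and $Z_2\in\ii'\otimes R$. Since $D$ is invariant, $[Z,Y]=0$. Thus $[Z_1,Y]=[Z_2,Y]$ lies in both $\ii_+\otimes R$ and $\ii'_+\otimes R$, hence in $\fl\otimes R$.

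Let $\delta$ be the derivation of $R$ along the vector field $[Z_1,Y]$. As $Z$ depends equivariantly on $Y$, we have $\delta Z=[Z_1,Z]$. Put
\[
\nabla_1=\delta-\ad Z_1,\qquad\nabla_2=\delta-\ad Z_2=\nabla_1+\ad Z .
\]
Then $[\nabla_1,\ad Z]=\ad(\delta Z-[Z_1,Z])=0$, so $\nabla_1$ and $\nabla_2$ commute. Moreover $\nabla_1$ preserves $\ii\otimes R$ and $\nabla_2$ preserves $\ii'\otimes R$. Choose $c$ with $\ii'\subset\varpi^{-c}\ii$. Expanding $(\nabla_2-\nabla_1)^n$ into the terms $\nabla_1^j\nabla_2^{n-j}$ gives
\[
(\ad Z)^n(\ii'\otimes R)\subset\varpi^{-c}\ii\otimes R\qquad\text{for all }n\ge0 .
\]

Now specialize to the given $Y$, which is regular semisimple. The operator $\ad Z$ has bounded powers, so its eigenvalues are integral. Hence $\langle Z,\beta^\vee\rangle$ is integral for every coroot $\beta^\vee$ of the centralizer of $Y$.

Let $\rho$ be the largest of the numbers $\val(\alpha(Y))$, and $\Phi'$ the set of roots attaining it. This is a root subsystem; let $W'$ be its Weyl group. Put $Y'=Y-|W'|^{-1}\sum_{w\in W'}wY$. It is a combination of coroots with coefficients of valuation at least $\rho$, so $\val\langle Z,Y'\rangle\ge\rho$. On the other hand,
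\[
\langle Z,Y'\rangle=\varpi\sum_\alpha\alpha(Y')/\alpha(Y).
\]
The summands with $\alpha\in\Phi'$ equal $1$, and the others have positive valuation. As $p>|\Phi'|$, we get $\val\langle Z,Y'\rangle=1$. Therefore $\rho\le1$.
\end{proof}

\subsection{Two vertices}

For a vertex $x$ of the reduced building of $G$ over $F$, let $\bbG_x$ be the connected reductive quotient at $x$. Its rank $\ell$ does not depend on $x$. An element $Y\in\g_{x,0}\cap\g_{0+}$ has nilpotent image in $\Lie\bbG_x$. Let $d_x(Y)$ be the dimension of the Springer fiber of that image.

\begin{prop}\label{prop:count}
Let $x,y$ be vertices, possibly equal, and put $\Lambda=\g_{x,0}\cap\g_{y,0}$. Then
\[
\int_{(\Lambda\cap\g_{0+})\smallsetminus\Omega}q^{d_x(Y)+d_y(Y)+\ell}\,dY\le Cq^{-1}\vol(\Lambda).
\]
\end{prop}

\begin{proof}
Choose an apartment over $F^\ur$ containing $x$ and $y$. The affine roots which vanish at one point and are nonnegative at the other define parabolic subgroups $P\subset\bbG_x$ and $P'\subset\bbG_y$ with a common Levi quotient. Let $\Gamma$ be their fiber product over this quotient. Reduction identifies $\Lambda/\Lambda_+$ with a $k$-form of $\Lie\Gamma$, where $\Lambda_+=\g_{x,0+}\cap\g_{y,0+}$. Every element of $\Gamma(\overline k)$ lifts to the intersection of the two parahoric subgroups of $G(F^\ur)$.

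For Borel subgroups $B\subset\bbG_x$ and $B'\subset\bbG_y$ over $\overline k$, with nilradicals $\fn_B$ and $\fn_{B'}$, put $\fu_{B,B'}=\Lie\Gamma\cap(\fn_B\times\fn_{B'})$. By the Bruhat decomposition, $\Gamma$ has finitely many orbits on such pairs, and each orbit contains a pair fixed by a maximal torus of $\Gamma$. Comparing root spaces, the stabilizer of $(B,B')$ has dimension $\ell+\dim\fu_{B,B'}$. So the variety
\[
\mathcal Z=\{(u,B,B'):u\in\fu_{B,B'}\}
\]
has dimension $\dim\Gamma-\ell$ over each orbit.

The pair $(B,B')$ determines two Iwahori subalgebras, hence a lattice $\fl$ as above and a linear surjection $\fl/\varpi\fl\to\fu_{B,B'}$. Let $E_{B,B'}\subset\fu_{B,B'}$ be the set of points on whose fiber the reduction of $D_\fl$ vanishes identically. It is a proper closed subset, cut out by equations of degree at most $\dim G$. These subsets are permuted by $\Gamma$. They therefore form a constructible subset $\mathcal E\subset\mathcal Z$ of dimension at most $\dim\Gamma-\ell-1$.

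The fiber of $\mathcal Z$ over a nilpotent $u\in\Lie\Gamma$ is a product of two Springer fibers. Let $\mathcal N_d$ be the set of $u$ for which it has dimension $d$. Let $\mathcal N'_d\subset\mathcal N_d$ be the subset for which it is contained in $\mathcal E$. Then
\[
\dim\mathcal N_d\le\dim\Gamma-\ell-d,\qquad\dim\mathcal N'_d\le\dim\Gamma-\ell-d-1 .
\]
Both sets are defined by formulas of bounded length in polynomials of bounded degree, so their closures have bounded degree. Hence each has at most $Cq^{\dim}$ rational points. The elements $Y$ reducing into $\mathcal N'_d$ thus contribute at most $Cq^{-1}\vol(\Lambda)$.

Suppose that $Y\in\Lambda$ reduces to $u\in\mathcal N_d\smallsetminus\mathcal N_d'$. Choose $(B,B')$ with $u\in\fu_{B,B'}\smallsetminus E_{B,B'}$. On the coset $Y+\Lambda_+$, the polynomial $D_\fl$ has coefficients in $\cO^\ur$ and nonzero reduction. So it is a unit outside a subset of relative measure at most $(\dim G)/q$. By Lemma \ref{lem:iwahori}, these cosets also contribute at most $Cq^{-1}\vol(\Lambda)$.
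\end{proof}

\section{Uniqueness theorem in depth zero}

In this section we prove Theorem \ref{thm:D} for the polar class $0$, with $1$ in place of $2$.

\subsection{Cuspidal families}

\begin{defn}[cuspidal family]
A \emph{cuspidal family} on $\g$ is a $G$-equivariant family $f=(f_x)$ of functions, indexed by the vertices, with the following properties. Each $f_x$ is supported in $\g_{x,0}\cap\g_{0+}$ and is inflated from $\Lie\bbG_x(k)$. Moreover $\sum_{n\in\fn}f_x(u+n)=0$ whenever $u$ lies in a proper parabolic subalgebra with nilradical $\fn$.
\end{defn}

The constant terms of $f_x$ along proper parabolic subalgebras of $\g$ vanish. Hence so do its orbital integrals at regular elements which are not elliptic.

\begin{lem}\label{lem:finite}
Let $n\ge0$, and let $\varphi$ be supported in $\g_{x,0}$ and invariant under $\g_{x,n+}$. Then $\int\varphi f_y=0$ for all $y$ outside a number of $G_{x,0}$-orbits which is bounded in terms of $n$ and $\dim G$. If $n=0$, the integral vanishes for all $y\ne x$.
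\end{lem}

\begin{proof}
In an apartment containing $x$ and $y$, choose a basis $\{a_i\}$ of the affine roots vanishing at $y$ such that all $a_i(x)\ge0$. Suppose that $a_i(x)>n$ for some $i$. Consider the standard maximal parabolic subalgebra of $\Lie\bbG_y(k)$ whose nilradical $\fn$ contains the root $a_i$. It contains the image of $\g_{x,0}\cap\g_{y,0}$, and $\fn$ lifts to $\g_{x,n+}\cap\g_{y,0}$. Averaging over this lift gives $\int\varphi f_y=0$.

The inequalities $0\le a_i(x)\le n$ leave boundedly many vertices $y$ in the apartment, and only $y=x$ if $n=0$. Finally, $G_{x,0}$ acts transitively on the apartments containing $x$.
\end{proof}

Thus $D_f(\varphi)=\sum_y\int\varphi f_y$ defines an invariant distribution supported in $\g_{0+}$. We use the following known result.

\begin{thm}[DeBacker, Waldspurger]\label{thm:DW}
An invariant distribution with spectrum in $\g_0$ agrees on $\g_{0+}$ with a linear combination of Fourier transforms of nilpotent orbital integrals. The restrictions to $\g_{0+}$ of these combinations are exactly the finite sums of parabolically induced distributions $\Ind_M^GD_f$, where $M$ is a Levi subgroup and $f$ is a cuspidal family on $\m$.
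\end{thm}

The first assertion is part of \cite[Theorem 2.1.5]{DeB02}. The second is proved in \cite{Wal21}; see also \cite[Sections 1.2 and 2.5]{Wal24}. In particular, all these distributions are locally constant functions on the regular set.

\subsection{Non-vanishing on $1$-regular elements}

\begin{prop}\label{prop:elliptic}
If $f$ is a nonzero cuspidal family, then $D_f$ is nonzero at some elliptic element of $\Omega$.
\end{prop}

\begin{proof}
Define $n_y\ge0$ by $\int|f_y|^2=n_y^2\vol(\g_{y,0})$, and choose a vertex $x$ at which it is largest. The image of $Y\in\g_{y,0}\cap\g_{0+}$ has a centralizer of dimension $2d_y(Y)+\ell$ in $\bbG_y$, with boundedly many components. Since $f_y$ is constant on orbits, it follows that
\begin{equation}\label{eq:size}
|f_y(Y)|\le C\,n_x\,q^{d_y(Y)+\ell/2}.
\end{equation}

Membership in $\Omega$ is read off from the Newton polygon of the characteristic polynomial of $\ad Y$. On $\Omega$ we have $\val(D(Y))\le\dim G$. Hence $\Omega\cap\g_{x,0}$ is invariant under $\g_{x,n+}$ for $n=\dim G$. Lemma \ref{lem:finite} now gives
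\[
D_f(\overline{f_x}\,\one_\Omega)=n_x^2\vol(\g_{x,0})-\sum_y\int_{\g\smallsetminus\Omega}\overline{f_x}\,f_y,
\]
where $y$ runs over boundedly many $G_{x,0}$-orbits.

Put $\Lambda_y=\g_{x,0}\cap\g_{y,0}$. Counting affine roots shows that the orbit of $y$ has at most $C[\g_{x,0}:\Lambda_y]$ elements. By \eqref{eq:size} and Proposition \ref{prop:count}, each of them contributes at most $Cq^{-1}n_x^2\vol(\Lambda_y)$ in absolute value. So the sum over $y$ is at most $Cq^{-1}n_x^2\vol(\g_{x,0})$. As $q$ is large, $D_f(\overline{f_x}\,\one_\Omega)\ne0$.

The orbital integrals of $\overline{f_x}\,\one_\Omega$ are supported on the elliptic elements of $\Omega$. The Weyl integration formula finishes the proof.
\end{proof}

\begin{thm}\label{thm:zero}
Let $\theta$ be an invariant distribution with support in $\g_{0+}$ and spectrum in $\g_0$. If $\theta$ vanishes on $\Omega$, then $\theta=0$.
\end{thm}

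\begin{proof}
Write $\theta=\sum_M\Ind_M^GD_{f_M}$, with one $M$ from each conjugacy class and with $f_M$ invariant under $N_G(M)$. Suppose that $\theta\ne0$. Choose $M$ of largest dimension with $f_M\neq0$.

By Proposition \ref{prop:elliptic}, $D_{f_M}(Y)\ne0$ for some $Y$ which is elliptic and $1$-regular in $\m$. The function $D_{f_M}$ is invariant under topologically nilpotent central elements of $\m$. By Lemma \ref{lem:shift}, we may therefore assume that $Y$ is $1$-regular in $\g$.

A Levi subalgebra containing $Y$ contains $\m$, because $Y$ is elliptic in $\m$. So the formula for an induced distribution shows that $\theta(Y)$ is a positive multiple of $D_{f_M}(Y)$. This is a contradiction.
\end{proof}

\part{Descent of invariant distributions}\label{part:descent}

\section{Restriction and spectral restriction}

In this section $H\subset G$ is a connected reductive subgroup of maximal rank, and $\theta$ is an $H$-invariant distribution on $\h$. Orthogonal complements are taken in $\h$.

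\subsection{Restriction to a centralizer}

Let $\m$ be the centralizer of a semisimple element. Let $U\subset\m$ be an open $M$-invariant set such that $\ad\eta$ is invertible on $\m^\perp$ for all $\eta\in U$. Then $H\times U\to\h$ is a submersion. So $\theta$, viewed as a generalized function, has a restriction $\theta|_U$ \cite{HC99}. Restriction is transitive, and $\supp(\theta|_U)=U\cap\supp\theta$.

\begin{lem}\label{lem:coord}
Let $Y\in\h$ be good of depth $r$. Let $\m=\h_Y$, $x\in\cB(M)$ and $u\ge r+\epsilon$. For $\eta\in Y+\m_{x,r+}$ and $\zeta\in\m^\perp_{x,u}$, there is a unique $V\in\m^\perp_{x,u-r}$ such that
\[
e^{\ad V}\eta=\eta+\kappa(\eta,\zeta)+\zeta\qquad\text{with }\kappa(\eta,\zeta)\in\m .
\]
We have $\kappa(\eta,\zeta)\in\m_{x,2u-r}$, and
\[
\kappa(\eta,\zeta)\equiv-\tfrac12\pr_\m[(\ad Y)^{-1}\zeta,\zeta]\pmod{\m_{x,(2u-r)+}}.
\]
For each $\zeta$, the map $\eta\mapsto\eta+\kappa(\eta,\zeta)$ is a bijection of $Y+\m_{x,r+}$. For test functions $g$ on $Y+\m_{x,r+}$ and $\beta$ on $\m^\perp_{x,u}$,
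\begin{equation}\label{eq:descent}
\theta(g\otimes\beta)\doteq\theta|_{Y+\m_{r+}}\Bigl(\eta\mapsto\int g(\eta+\kappa(\eta,\zeta))\,\beta(\zeta)\,d\zeta\Bigr).
\end{equation}
\end{lem}

\begin{proof}
Since $Y$ is good, $\ad\eta$ maps $\m^\perp_{x,s}$ isomorphically onto $\m^\perp_{x,s+r}$ for every $s$. It agrees with $\ad Y$ on the graded pieces. Each application of $\ad V$ raises depth by $u-r\ge\epsilon$, and the factorials are harmless because $p>Ce$. Successive approximation gives a unique $V$. It satisfies $V\equiv-(\ad Y)^{-1}\zeta$ modulo $\m^\perp_{x,(u-r)+}$.

The term $[V,\eta]$ lies in $\m^\perp$. So the leading term of $\kappa$ is $\frac12\pr_\m[V,[V,\eta]]$, which gives the congruence. Changing $\eta$ by an element of $\m_{x,s}$ changes $\kappa$ by an element of $\m_{x,s+\epsilon}$. Hence $\eta\mapsto\eta+\kappa(\eta,\zeta)$ is a measure-preserving bijection. Formula \eqref{eq:descent} is the change of variables $(\eta,\zeta)\mapsto e^{\ad V}\eta$, combined with the invariance of $\theta$.
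\end{proof}

Note that $\kappa(\eta,\zeta)$ lies in $\m_{x,u+}$ and is orthogonal to the center of $\h$. Suppose that $g$ transforms under translation by $\m_{x,u+}$ through a character $\psi_Z$, with $Z$ central in $\h$. Then \eqref{eq:descent} becomes
\begin{equation}\label{eq:simple}
\theta|_{Y+\m_{r+}}(g)\doteq\theta\bigl(g\otimes\one_{\m^\perp_{x,u}}\bigr).
\end{equation}

\begin{defn}[restriction and spectral restriction]
Fix a level $t$. For a $t$-head $Y$, let $\theta_Y$ be the restriction of $\theta$ to $Y+(\h_Y)_t$, extended by zero to $\h_Y$. For a $(-t)$-head $X$, let $\theta^X$ be the distribution on $\h_X$ given by $\theta^X(g)=\check\theta_X(\hat g)$. Here $\check\theta_X$ is formed with the level $-t$.
\end{defn}

Applying Lemma \ref{lem:coord} and \eqref{eq:simple} to the good summands of a head, one after another, we get:

\begin{cor}\label{cor:head}
Let $Y$ be a $t$-head, $\m=\h_Y$ and $x\in\cB(M)$.
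\begin{enumerate}
\item Every element of $Y+\h_{x,t}$ is $H$-conjugate to an element of $Y+\m_{x,t}$.
\item Let $u\ge t$. If $g$ is supported in $Y+\m_{x,t}$ and invariant under $\m_{x,u+}$, then $\theta_Y(g)\doteq\theta(g\otimes\one_{\m^\perp_{x,u}})$.
\end{enumerate}
\end{cor}

\subsection{Detecting the spectrum}

We need a second part of DeBacker's homogeneity theorem \cite[Theorem 2.1.5]{DeB02}. Let $S$ be an invariant distribution on $\m$. Assume that $S(\one_{\eta+\m_{x,t+}})=0$ whenever $x\in\cB(M)$, $s\le t$, $\eta\in\m_{x,s}$, and $\eta+\m_{x,s+}$ contains no nilpotent element. If $S$ vanishes on $C(\m_{x,t}/\m_{x,t+})$ for all $x$, then it vanishes on $C_c(\m/\m_{x,t+})$ for all $x$.

\begin{lem}\label{lem:detect}
Assume that $\theta$ is supported in $\h_t$. Let $X$ be a $(-t)$-head, put $\m=\h_X$, and assume that the spectrum of $\theta$ meets $X+\m_{-t}$. Then there are $x\in\cB(M)$ and a test function $h$ on $\m$ with
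\[
\supp h\subset\m_{x,t},\qquad\supp\hat h\subset X+\m_{x,-t},\qquad\theta^X(h)\ne0 .
\]
\end{lem}

\begin{proof}
Put $S(g)=\theta^X(\psi_{-X}g)$. We check DeBacker's hypothesis. Let $x,s,\eta$ be as above. The Fourier transform of $\psi_{-X}\one_{\eta+\m_{x,t+}}$ is supported in $X+\m_{x,-t}$ and invariant under $\m_{x,-s+}$. Apply Corollary \ref{cor:head}(2) to $\check\theta$ with $u=-s$. It shows that $S(\one_{\eta+\m_{x,t+}})$ is the value of $\theta$ on a function supported in $\eta+\h_{x,s+}$. By (P3), this coset does not meet $\h_{s+}\supset\h_t$. So the value is zero.

By assumption $\check\theta_X\neq0$. Hence it is nonzero on a function supported in some $X+\m_{x,-t}$. This says that $S$ is nonzero on $C_c(\m/\m_{x,t+})$. By DeBacker's theorem, $S(g)\ne0$ for some $x$ and some $g\in C(\m_{x,t}/\m_{x,t+})$. Take $h=\psi_{-X}g$.
\end{proof}

\subsection{The two restrictions commute}

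We begin with a single step on each side. Let $X$ and $Y$ be good elements of one Cartan subalgebra, of depths $-R$ and $r$, with $r<R$. In the next lemma, a subscript $Y$ means restriction to $Y$ plus elements of depth greater than $r$. A superscript $X$ means spectral restriction to $X$ plus elements of depth greater than $-R$.

\begin{lem}\label{lem:square}
Let $\m=\h_X\cap\h_Y$ and $x\in\cB(M)$. If $\supp g\subset Y+\m_{x,r+}$ and $\supp\hat g\subset X+\m_{x,-R+}$, then $(\theta_Y)^X(g)\doteq(\theta^X)_Y(g)$. The factor is independent of $g$ and $\theta$.
\end{lem}

\begin{proof}
Write $\h=\m\oplus\fa\oplus\fb\oplus\fc$ orthogonally, with $\h_X=\m\oplus\fa$ and $\h_Y=\m\oplus\fb$. The function $g$ transforms under $\m_{x,R}$ by $\psi_{-X}$, and $\hat g$ transforms under $\m_{x,-r}$ by $\psi_Y$. Applying \eqref{eq:simple} in $\h_X$, and on the Fourier side in $\h_Y$, we find
\[
(\theta^X)_Y(g)\doteq\theta^X(g\otimes\one_{\fa_{x,R}}),\qquad(\theta_Y)^X(g)\doteq\theta_Y(g\otimes\one_{\fb_{x,r+}}).
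\]
Put $u=(R+r)/2$ and $\varphi=g\otimes\one_{\fa_{x,R}}\otimes\one_{\fb_{x,r+}}\otimes\one_{\fc_{x,u}}$. We show that both right-hand sides are nonzero multiples of $\theta(\varphi)$.

First apply \eqref{eq:descent} at $Y$, with $\beta=\one_{\fa_{x,R}}\otimes\one_{\fc_{x,u}}$. Here $\kappa$ lies in $(\h_Y)_{x,R}$, under which $g\otimes\one_{\fb_{x,r+}}$ transforms by $\psi_{-X}$. Hence
\[
\theta(\varphi)\doteq\theta_Y(g\otimes\one_{\fb_{x,r+}})\sum_{\zeta\in\fc_{x,u}/\fc_{x,u+}}\psi\bigl(\tfrac12\langle\ad X(\ad Y)^{-1}\zeta,\zeta\rangle\bigr).
\]
The operator $\ad X(\ad Y)^{-1}$ is symmetric, and it maps $\fc_{x,u}/\fc_{x,u+}$ isomorphically onto its dual $\fc_{x,-u}/\fc_{x,-u+}$. So the sum is a nondegenerate quadratic Gauss sum, and it is not zero.

Next, $\hat\varphi\doteq\hat g\otimes\one_{\fa_{x,-R+}}\otimes\one_{\fb_{x,-r}}\otimes\one_{\fc_{x,-u+}}$. Apply \eqref{eq:descent} to $\check\theta$ at $X$, with $-u$ in place of $u$ and $\beta=\one_{\fb_{x,-r}}\otimes\one_{\fc_{x,-u+}}$. On the support of $\beta$ we have $\kappa\in(\h_X)_{x,-r+}$, under which $\hat g\otimes\one_{\fa_{x,-R+}}$ is invariant. Hence $\theta(\varphi)\doteq\theta^X(g\otimes\one_{\fa_{x,R}})$.
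\end{proof}

\begin{defn}[adapted functions]
Let $X$ be a $(-t)$-head and $Y$ a $t$-head in the same Cartan subalgebra, and put $\m=\h_X\cap\h_Y$. A test function $h$ on $\m$ is \emph{adapted to $(X,Y)$} if $\supp h\subset Y+\m_{x,t}$ and $\supp\hat h\subset X+\m_{x,-t}$ for some $x\in\cB(M)$.
\end{defn}

\begin{prop}\label{prop:commute}
If $h$ is adapted to $(X,Y)$, then $(\theta_Y)^X(h)\doteq(\theta^X)_Y(h)$.
\end{prop}

\begin{proof}
Let $X_1,\dots,X_a$ and $Y_1,\dots,Y_b$ be the good summands. Number them so that their depths $-R_i$ and $r_j$ satisfy
\[
r_1<\dots<r_b<t<R_a<\dots<R_1 ,
\]
and put $r_{b+1}=R_{a+1}=t$. Let $\h^{i,j}$ be the centralizer of $X_1,\dots,X_i,Y_1,\dots,Y_j$. With $x$ the point attached to $h$, let $\cC^{i,j}$ be the space of test functions $g$ on $\h^{i,j}$ such that
\[
\supp g\subset Y+\h^{i,j}_{x,r_{j+1}},\qquad\supp\hat g\subset X+\h^{i,j}_{x,-R_{i+1}} .
\]

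A monotone lattice path from $(0,0)$ to $(i,j)$ turns $\theta$ into an invariant distribution on $\h^{i,j}$. A step raising the second index to $j$ is restriction to $Y_1+\dots+Y_j$ plus elements of depth greater than $r_j$. A step raising the first index is the analogous spectral restriction.

Take a step from $(i,j-1)$ to $(i,j)$, and let $g\in\cC^{i,j}$. Formula \eqref{eq:simple} applies with $u=R_{i+1}$ and $Z=-(X_1+\dots+X_i)$. It expresses the new distribution on $g$ as the old one on an element of $\cC^{i,j-1}$. By Fourier transform, the same holds for steps of the other kind. So at each step, the values on the new space $\cC$ depend only on the values on the old one.

The two ways around a unit square ending at $(i,j)$ give proportional values on $\cC^{i,j}$. This is Lemma \ref{lem:square} for $X_i$ and $Y_j$ in $\h^{i-1,j-1}$. The earlier summands are central there, and are removed by a translation and multiplication by a character. Consequently all paths to $(a,b)$ give proportional values on $h\in\cC^{a,b}$. The two extreme paths give the two sides of the assertion.
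\end{proof}

\part{Representations distinguished by their characters on $2$-regular elements}\label{part:char}

\section{The uncertainty principle}

In this section we combine Parts \ref{part:zero} and \ref{part:descent} to prove Theorem \ref{thm:D}. The following lemma will keep different parts of the spectrum from cancelling each other. For a subgroup $W'\subset W$, put $P_{W'}=|W'|^{-1}\sum_{w\in W'}w$.

\begin{lem}\label{lem:extreme}
Let $\cX$ be a nonempty subset of a $\mathbb Z_{(p)}[W]$-module, with at most $N|W|$ elements. Then $\cX$ has an \emph{extreme} element $\lambda$: if $\mu\in\cX$ and $P_{W'}\mu=\lambda$ for some $W'$, then $\mu=\lambda$.
\end{lem}

\begin{proof}
Otherwise there is a cycle. That is, there are $\lambda\in\cX$ and averaging operators $P_1,\dots,P_n$, with $n\le N|W|$, such that $P_n\cdots P_1\lambda=\lambda$ and $P_1\lambda\ne\lambda$.

In the regular representation of $W$ over $\mathbb R$, the $P_i$ are orthogonal projections. A vector fixed by their product is therefore fixed by $P_1$. As $\mathbb Q[W]$ is semisimple, it follows that $1-P_1=Q\,(1-P_n\cdots P_1)$ for some $Q\in\mathbb Q[W]$. There are boundedly many possibilities for $(W,P_1,\dots,P_n)$, so we may assume that $p$ does not divide the denominators of $Q$. Then $P_1\lambda=\lambda$, a contradiction.
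\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Assume that $\theta\ne0$. We use the level $t=1+\epsilon$, so that $\g_t=\g_{1+}$ and $\g_{-t}=\g_{-1}$. Call a pair $(X,Y)$ \emph{visible} if $(\theta_Y)^X(h)\ne0$ for some adapted $h$. By Proposition \ref{prop:commute}, it is the same to ask that $(\theta^X)_Y(h)\ne0$. Lemma \ref{lem:detect}, applied to the translate of $\theta_Y$ by $-Y$, gives the following criterion.
\begin{itemize}
\item[$(*)$] Let $Y$ be a $t$-head and $X$ a $(-t)$-head in $\g_Y$. If the spectrum of $\theta_Y$ meets $X+(\g_X\cap\g_Y)_{-t}$, then $(X,Y)$ is visible.
\end{itemize}

\emph{Step 1: choice of $X$.} Some $\theta_Y$ is nonzero, so visible pairs exist by $(*)$. Let $\cX\subset\ft(\overline F)/\ft(\overline F)_{-1}$ be the $W$-stable set formed by the classes of the conjugates of $X$, for all visible pairs $(X,Y)$. For such a pair we have $\theta^X\ne0$, so the spectrum of $\theta$ meets $X+(\g_X)_{-1}$. Hence $|\cX|\le N|W|$. By Lemma \ref{lem:extreme}, there is a visible pair $(X,Y)$ for which the class of $X$ is extreme. Let $h$ be an adapted function witnessing visibility, and put $\m=\g_X\cap\g_Y$.

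\emph{Step 2: we may assume that $\g_Y=\m$.} Let $\z$ be the center of $\g_X$. For $Z\in\z_{0+}$, put
\[
c(Z)=\theta^X|_{Y+Z+\m_t}\bigl(h(\cdot-Z)\bigr).
\]
Then $c(0)\ne0$. By Corollary \ref{cor:head}(2), there is a test function $\varphi$ on $\g_X$ such that
\[
c(Z)=\theta^X(\varphi(\cdot-Z))=\check\theta_X(\psi_Z\hat\varphi)\qquad\text{for all }Z\in\z_{0+}.
\]
The support of $\check\theta_X$ lies in the spectrum of $\theta$. Its projection to $\z$ therefore meets at most $N|W|$ cosets of $\z_0$. So $c$ is a nonzero linear combination of at most $N|W|$ characters of the compact group $\z_{0+}$.

For the probability measure on $\z_{0+}$, this gives $\|c\|_\infty^2\le N|W|\,\|c\|_2^2$. Hence $c$ is nonzero on a set of measure at least $1/(N|W|)$. By Lemma \ref{lem:shift} and the size of $q$, this set contains a $Z$ such that $\val(\alpha(Y+Z))\le1$ for all roots $\alpha$ outside $G_X$.

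Choose a $t$-head $Y'$ congruent to $Y+Z$ modulo $\ft_t$, where $\ft$ is the Cartan subalgebra containing $X$ and $Y$. The roots vanishing on $Y'$ are those with $\val(\alpha(Y+Z))>1$, that is, the roots of $M$. So $\g_{Y'}=\m$, and $Y'-Y-Z$ is central in $\m$ of depth at least $t$. Thus $h(\cdot-Z)$ is adapted to $(X,Y')$, and this pair is visible. We replace $Y$ by $Y'$.

\emph{Step 3: isolating $X$.} Now $X$ lies in the center $\z'$ of $\m=\g_Y$, and $\theta_Y(h)=(\theta_Y)^X(h)\ne0$. Translate $\psi_{-X}\theta_Y$ by $-Y$, and let $\theta'$ be the average of the result over translations by $\z'_{1+}$. This is an invariant distribution supported in $\m_{1+}$. It is nonzero, because $\psi_Xh$ is invariant under $\z'_{1+}$.

We claim that the spectrum of $\theta'$ lies in $\m_{-1}$. It consists of the elements $\xi-X$, where $\xi$ is in the spectrum of $\theta_Y$ and $\pr_{\z'}\xi\in X+\z'_{-1}$. Given such a $\xi$, choose a $(-t)$-head $X'$ in $\m$ with $\xi\in X'+(\m_{X'})_{-t}$. By $(*)$, the pair $(X',Y)$ is visible. Moreover $\pr_{\z'}X'\in X+\z'_{-1}$.

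On a Cartan subalgebra $\ft'$ of $\m$ containing $X'$, the projection to $\z'$ is the average over the Weyl group of $M$. Since the class of $X$ is extreme, $X'\in X+\ft'_{-1}$. Hence $\xi\in X+\m_{-1}$, as claimed.

\emph{Step 4: conclusion.} The distribution $\eta\mapsto\theta'(\varpi\eta)$ has support in $\m_{0+}$ and spectrum in $\m_0$. By Theorem \ref{thm:zero}, $\theta'$ does not vanish on the set $U$ of elements of $\m_{1+}$ which are $2$-regular in $\m$. As $U$ is stable under $\z'_{1+}$, the distribution $\theta_Y$ does not vanish on $Y+U$.

On $Y+U$, the roots of $M$ have valuation at most $2$, and the other roots have valuation at most $1$. So the support of $\theta$ contains a $2$-regular element.
\end{proof}

\section{Characterization on $2$-regular elements}

In this section we cut an irreducible character into pieces to which Theorem \ref{thm:D} applies. We use Harish-Chandra's theorem that characters are locally integrable functions, locally constant on the regular set \cite{HC99}.

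\subsection{Base points}

For semisimple $s\in G$, let $P_s$ be the parabolic subgroup contracted by $s$. Let $M_s$ be its Levi factor on whose Lie algebra the eigenvalues of $\Ad(s)$ are units. We call $s$ a \emph{base point} if $\Ad(s)$ has finite order prime to $p$ on $\Lie M_s$.

Every regular semisimple $\gamma$, lying in a maximal torus $T$, can be written $\gamma=s\exp Y$ with $s\in T$ a base point and $Y\in\ft_{0+}$. Indeed, the image of $\gamma$ in the adjoint group of $M_\gamma$ is compact. Its topologically unipotent part is the image of some $\exp Y$, with $Y\in\ft_{0+}$ in the derived algebra of $\Lie M_\gamma$.

Let $s$ be a base point and $H$ its connected centralizer. For $Y\in\h_{0+}$ and $n\ge0$,
\begin{equation}\label{eq:regular}
s\exp Y\text{ is $n$-regular in }G\iff Y\text{ is $n$-regular in }\h .
\end{equation}
This is because $\val(\alpha(s\exp Y)-1)$ equals $\val(\alpha(Y))$ for the roots of $H$, and is at most $0$ for the other roots. For a representation $\pi$ of finite length, define
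\[
\theta_{\pi,s}(Y)=\Theta_\pi(s\exp Y)\qquad(Y\in\h_{0+}),
\]
and extend this function by zero to $\h$.

\subsection{The polar classes of a character}

Let $K=G_{x,0+}$ and $\fk=\g_{x,0+}$. Since $p>Ce$, the $(p-2)$-th term of the lower central series of $\fk$ lies in $p\fk$. So the orbit method applies to $K$ \cite{GS09}. The irreducible characters of $K$ correspond to the $K$-orbits $O\subset\g/\g_{x,0}$, by
\[
\chi_O(\exp Y)=|O|^{-1/2}\sum_{\xi\in O}\psi_\xi(Y).
\]
Write $\rho_{x,\xi}$ for the representation attached to the orbit of $\xi$.

\begin{lem}\label{lem:glauberman}
Assume that $\Ad(s)$ has finite order prime to $p$ on $\g$. Then $\theta_{\pi,s}$ is locally integrable. If $x\in\cB(H)$, $\xi\in\h$ and $\theta_{\pi,s}(\psi_{-\xi}\one_{\h_{x,0+}})\ne0$, then $\pi$ contains $\rho_{x,\xi}$.
\end{lem}

\begin{proof}
The element $s$ acts on the pro-$p$ group $K$ by an automorphism of order prime to $p$, with fixed group $K^s=\exp\h_{x,0+}$. By coprime action, conjugation gives a bijection $K\times^{K^s}sK^s\to sK$, compatible with the invariant measures. This proves local integrability. It also identifies class functions on $K^s$ with $K$-invariant functions on $sK$. So, when tested against class functions on $K^s$, the function $u\mapsto\Theta_\pi(su)$ is the sum of the traces of $su$ on the $s$-stable $K$-isotypic components of $\pi$.

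We recall Glauberman's correspondence $\chi\mapsto\chi^*$ \cite[Chapter 13]{Isa76}. On the $\chi$-isotypic component, the trace of $su$ is a constant multiple of $\chi^*(u)$. The correspondence can be computed in stages along subgroups of the acting cyclic group. For a group of prime order $l$, the character $\chi^*$ is the unique constituent of the restriction of $\chi$ whose multiplicity is prime to $l$.

If the orbit $O$ is $s$-stable, then $O^s\subset\h/\h_{x,0}$ is a single $K^s$-orbit, again by coprime action. We claim that $\chi_O^*=\chi_{O^s}$. It is enough to treat an automorphism of prime order $l$. For $Y\in\fk^s$, the terms of $\sum_{\xi\in O}\psi_\xi(Y)$ with $\xi\notin O^s$ fall into groups of $l$ equal terms. Hence
\[
|O|^{1/2}\chi_O|_{K^s}\equiv|O^s|^{1/2}\chi_{O^s}\pmod l .
\]
Taking inner products with the irreducible characters of $K^s$ proves the claim, since $l\ne p$.

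Thus only the $\rho_{x,\xi}$-isotypic component can contribute to the integral of $\theta_{\pi,s}$ against $\psi_{-\xi}$.
\end{proof}

\begin{prop}\label{prop:polar}
Let $\pi$ be irreducible and $s$ a base point. Then $\theta_{\pi,s}$ is locally integrable, and its spectrum meets a number of polar classes of $\h$ bounded in terms of $\dim G$. If $\pi$ has depth zero, the spectrum lies in $\h_0$.
\end{prop}

\begin{proof}
For all $Y\in\h_{0+}$ we have $P_{s\exp Y}=P_s$. By Casselman's theorem \cite{Cas77}, $\Theta_\pi$ agrees at the regular elements $s\exp Y$ with the character of the unnormalized Jacquet module of $\pi$ along $P_s$. That module has length bounded in terms of $|W|$ \cite{BZ77}. It has depth zero if $\pi$ does \cite{MP96}. So we may assume that $M_s=G$.

Let us say that a polar class $\lambda$ of $\g$ \emph{occurs} in $\pi$ if $\pi$ contains some $\rho_{x,\xi}$ such that every element of $\xi+\g_{x,0}$ has polar class $\lambda$. The class $0$ occurs if $\pi$ has depth zero.

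At most one class occurs. Indeed, suppose that $\pi$ contains $\rho_{x,\xi}$ and $\rho_{x',\xi'}$. As $\pi$ is irreducible, after conjugating the second they have a common constituent on $G_{x,0+}\cap G_{x',0+}$. Take the inner product of their characters over $\g_{x,0+}\cap\g_{x',0+}$. We find that a $G_{x,0+}$-conjugate of $\xi$ and a $G_{x',0+}$-conjugate of $\xi'$ agree modulo $\g_{x,0}+\g_{x',0}$. So $\xi+\g_{x,0}$ meets a conjugate of $\xi'+\g_{x',0}$, and the two classes coincide.

Now let $\xi_0$ lie in the spectrum of $\theta=\theta_{\pi,s}$. We use the level $t=\epsilon$. Choose a $(-\epsilon)$-head $X$ in $\h$ with $\xi_0\in X+\m_{-\epsilon}$, where $\m=\h_X$. By Lemma \ref{lem:detect}, there are $x\in\cB(M)$ and $\xi\in X+\m_{x,-\epsilon}$ with $\check\theta_X(\one_{\xi+\m_{x,0}})\ne0$. Corollary \ref{cor:head}(2), with $u=0$, gives $\check\theta(\one_{\xi+\h_{x,0}})\ne0$. By Lemma \ref{lem:glauberman}, $\pi$ contains $\rho_{x,\xi}$.

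By Corollary \ref{cor:head}(1), applied in $\g$, every element of $\xi+\g_{x,0}$ has the polar class of $X$. This is also the class of $\xi_0$, which therefore occurs in $\pi$. So the whole spectrum lies in one polar class of $\g$, and hence in at most $|W|$ polar classes of $\h$.
\end{proof}

We can now prove the characterization theorems.

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Let $\pi_1,\dots,\pi_N$ be pairwise non-isomorphic and irreducible. Suppose that $\Theta=\sum_ic_i\Theta_{\pi_i}$ vanishes on the $2$-regular elements. Let $s$ be a base point. By \eqref{eq:regular}, the invariant distribution $\sum_ic_i\theta_{\pi_i,s}$ vanishes on the $2$-regular elements of $\h$. By Proposition \ref{prop:polar}, its spectrum meets boundedly many polar classes. Theorem \ref{thm:D}, applied to $H$ with this bound in place of $N$, shows that it is zero.

Every regular semisimple element has the form $s\exp Y$, so $\Theta=0$. By linear independence of characters, all the $c_i$ vanish. This proves Theorem \ref{thm:A}.

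If the $\pi_i$ have depth zero, then the spectrum lies in $\h_0$, however many of them there are. Using Theorem \ref{thm:zero} in place of Theorem \ref{thm:D}, we obtain Theorem \ref{thm:B}.
\end{proof}

\section{Application to the local Jacquet--Langlands correspondence}

We use the following results of Waldspurger \cite{Wal97}. Let $H^*$ be the quasi-split inner form of $H$. Every test function $f$ on $\h$ has a transfer $f^*$ on $\h^*$ with matching stable orbital integrals. Transfer commutes with the Fourier transform up to a nonzero constant. Finally, the Fourier transform preserves stable distributions.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $s\in G$ be a base point, with connected centralizer $H$. By \cite[Corollary 2.2 and Lemma 3.3]{Kot82}, we may choose the inner twist $G\to G^*$, within its class, with the following property. It carries $s$ to a rational element $s^*$, and it restricts to an inner twist from $H$ to the connected centralizer $H^*$ of $s^*$, which is quasi-split. Then $s^*$ is a base point. We choose the invariant forms on $\h$ and $\h^*$ compatibly.

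Put $\theta(Y)=\Theta(s\exp Y)$ on $\h_{0+}$ and $\theta^*(Y^*)=\Theta^*(s^*\exp Y^*)$ on $\h^*_{0+}$. The distribution $\theta^*$ is stable, so $\theta'(f)=\theta^*(f^*)$ defines an invariant distribution on $\h$. By the Weyl integration formula, with compatible measures, it is the function $Y\mapsto\theta^*(Y^*)$, where $Y^*$ is related to $Y$.

By Proposition \ref{prop:polar}, the spectrum of $\theta^*$ meets only a bounded set $\mathcal P$ of polar classes. Suppose that $\hat f$ is supported away from $\mathcal P$. Then the stable orbital integrals of $\widehat{f^*}$ vanish on the open and closed set of elements with polar class in $\mathcal P$. Since the Fourier transform of $\theta^*$ is stable and supported in that set, $\theta'(f)=0$. So the spectrum of $\theta'$ meets only classes in $\mathcal P$.

It follows that the spectrum of $\theta-\theta'$ meets boundedly many polar classes. By hypothesis, \eqref{eq:regular} and local constancy, $\theta-\theta'$ vanishes on the $2$-regular elements. Theorem \ref{thm:D} gives $\theta=\theta'$. As $s$ was arbitrary, the theorem follows.
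\end{proof}

\end{document}
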